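\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Hb{\overline{\mathbb{H}}}
\def\eps{\varepsilon}
\def\T{\mathsf{T}}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Poisson Statistics for L\'evy Matrices]{Poisson Statistics of Eigenvalues in the Localized Phase of L\'evy Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a real symmetric $N\times N$ matrix whose entries on and above the diagonal are independent symmetric $\alpha$-stable variables of scale $N^{-1/\alpha}$, where $0<\alpha<1$. An explicit function $\Lambda$ of the energy is predicted to divide the spectrum of $H$ into two phases, with localized eigenvectors and Poisson statistics where $\Lambda<1$. We prove this half of the prediction. For every $E\neq0$ with $\Lambda(E)<1$, the number of eigenvalues in a window of length of order $1/N$ at $E$ is within total variation distance $O(N^{-c})$ of a Poisson variable. The corresponding eigenvectors have almost all of their mass on a bounded number of coordinates. We use the Chen-Stein method and control the long-range dependence by conditioning on all rows but one. The necessary smoothing comes from a density bound for quadratic forms in stable variables which is uniform in the form and in the dimension.
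\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

L\'evy matrices were introduced by P. Cizeau and J.-P. Bouchaud \cite{CB}. They are among the few mean field models which are expected to have an Anderson transition. Their limiting spectral distribution, which has unbounded support, was determined by G. Ben Arous and A. Guionnet \cite{BAG}. The current picture of the transition is due to E. Tarquini, G. Biroli and M. Tarzia \cite{TBT}. For $\alpha<1$ they predict a mobility edge, given by an equation $\Lambda(E)=1$. On one side of it the eigenvectors should be delocalized and the local statistics should be those of the Gaussian Orthogonal Ensemble (GOE). On the other side the eigenvectors should be localized and the local statistics should be Poisson.

A. Aggarwal, P. Lopatto and H.-T. Yau \cite{ALY} proved GOE statistics at small energies, for all $\alpha$ outside a countable set. The results on the localized side are coarser. C. Bordenave and A. Guionnet \cite{BG} proved a weak form of localization for $\alpha<2/3$ and large energies. A. Aggarwal, C. Bordenave and P. Lopatto \cite{ABL}, whose work is the closest to ours, proved delocalization on $\{\Lambda>1\}$ and localization on the unbounded components of $\{\Lambda<1\}$. They also showed that the mobility edge is unique for $\alpha$ near $0$ or $1$. In both \cite{BG} and \cite{ABL}, localization refers to an average over the eigenvectors in an interval much longer than the level spacing. It does not describe individual eigenvalues or eigenvectors. Poisson statistics are known for the extreme eigenvalues, which are of order $N^{1/\alpha}$ \cite{ABP,Sos}. We are not aware of an earlier proof at any finite energy.

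We prove Poisson statistics, with a rate, at every nonzero energy in $\{\Lambda<1\}$, together with localization of the individual eigenvectors; see Theorem~\ref{thm:main}. The energy need not lie in an unbounded component of this set. Throughout, the entries are exactly stable. We do not treat other laws in the same domain of attraction.

The usual proof of Poisson statistics, due to N. Minami \cite{Min}, cuts the system into independent boxes; see \cite{vSW} and \cite{FZ} for Poisson limits in ultrametric and band matrices. A L\'evy matrix has no such boxes, and its diagonal is too small to serve as a random potential. We follow instead an idea of A. Bendikov, A. Braverman and J. Pike \cite{BBP}. In their hierarchical model every eigenvalue is the sum of a local term with bounded density and a term shared with distant eigenvalues. They apply the Chen-Stein method \cite{AGG}, and they bound its long-range error by showing that the chance of hitting a small window hardly changes when one conditions on the shared term. For us the shared term is a minor of order $N-1$ and the local term is the remaining row.

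We now define the model. Fix $\alpha\in(0,1)$ and put $\sigma=\alpha/2$. Let $X$ be a symmetric $\alpha$-stable variable, normalized so that $t^{\alpha}\P\{|X|>t\}\to1$ as $t\to\infty$. The \emph{L\'evy matrix} $H$ is the symmetric $N\times N$ matrix whose entries $H_{jk}$, $j\leq k$, are independent copies of $N^{-1/\alpha}X$. Its eigenvalues $\lambda_i$ are almost surely simple, and we denote real unit eigenvectors by $\psi_i$.

We use the following standard facts \cite{ST,Zol}. A nondegenerate stable law of index $p<1$ has a density which is bounded, Lipschitz, $O(|x|^{-1-p})$, and positive in the interior of its support. In particular, the density $q$ of $N^{-1/\alpha}X$ satisfies
\begin{equation}\label{eq:q}
q(x)\leq C\min\{|x|^{-1},N^{-1}|x|^{-1-\alpha}\}.
\end{equation}
Moreover, $X$ has the law of a product $d\cdot g$ of independent variables, where $g$ is standard normal, $d>0$, and
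\begin{equation}\label{eq:mix}
\E e^{-\zeta d^2}=\exp\left(-\Gamma(1-\sigma)\zeta^{\sigma}/\E|g|^{\alpha}\right),\qquad\re\zeta\geq0.
\end{equation}
The tail $\P\{d>t\}$ is asymptotic to a positive multiple of $t^{-\alpha}$.

\subsection*{Notation}

The energy $E\neq0$ is fixed. Positive constants $C,c$ may change from line to line. They may depend on $\alpha$, $E$ and other fixed parameters, but never on $N$. We write $\Hb$ for the closed upper half-plane, $e_j$ for the coordinate vectors, $\|\cdot\|$ for the Euclidean norm, and $\mathrm{B}$ for the Beta function. Also $a\wedge b=\min\{a,b\}$ and $x_\pm=\max\{\pm x,0\}$. The law of $W$ is $\mathscr{L}(W)$, the Poisson law of mean $\mu$ is $\Poi(\mu)$, and $\|P-P'\|_{TV}=\sup_A|P(A)-P'(A)|$.

\subsection*{Outline}

In Section~\ref{sec:cavity} we study the limiting equation for the resolvent and define $\Lambda$. Section~\ref{sec:rows} contains the estimates obtained by averaging over one row of $H$. The main result is stated in Section~\ref{sec:poisson} and proved in Section~\ref{sec:rates}. Two auxiliary facts about independent random variables are proved in the Appendix.

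\section{The cavity equation}\label{sec:cavity}

Let $\mathcal{K}$ be the sector formed by the numbers $y=a_+e^{-i\pi\sigma/2}+a_-e^{i\pi\sigma/2}$ with $a_+,a_-\geq0$. Let $S_+,S_-$ be independent positive variables with Laplace transform $\exp(-\Gamma(1-\sigma)t^\sigma)$. For $y\in\mathcal{K}$ set
\[
\Sigma_y=a_+^{1/\sigma}S_+-a_-^{1/\sigma}S_-,\qquad R_y=-\frac{1}{E+\Sigma_y}.
\]
Then
\begin{equation}\label{eq:char}
\E e^{it\Sigma_y}=\exp\left(-\Gamma(1-\sigma)t^\sigma y\right),\qquad t>0.
\end{equation}
Away from the origin, each of the two terms of $\Sigma_y$ has density at most $C/|x|$, uniformly in $y$. The same is true of $\Sigma_y$, because one of the terms has modulus at least $|\Sigma_y|/2$. Any real variable $Z$ with such a density bound satisfies
\begin{equation}\label{eq:neg}
\P\{|x+Z|\leq t\}\leq Ct/|x|,\qquad\E|x+Z|^{-p}\leq C|x|^{-p}\qquad(x\neq0,\ 0<p<1).
\end{equation}

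Define $\varphi(y)=\E(-iR_y)^\sigma$. This is the point of $\mathcal{K}$ with coordinates $\E(R_y)_\pm^\sigma$. The \emph{cavity equation} $y=\varphi(y)$ is the equation of \cite{CB,BAG} at a real energy.

We will need a regularized version of $\varphi$. For $0\leq\kappa\leq1$ and $w\in\Hb$ put $F_\kappa(w)=(\kappa-iw)^{-\sigma}$ and $\varphi_\kappa(y)=\E F_\kappa(E+\Sigma_y)$, so that $\varphi_0=\varphi$. For $\kappa>0$,
\begin{equation}\label{eq:F}
F_\kappa(w)=\frac1{\Gamma(\sigma)}\int_0^\infty t^{\sigma-1}e^{-\kappa t+itw}dt,\qquad
|F_\kappa(w)-F_0(w)|\leq C\kappa^{1/4}|w|^{-\sigma-1/4}.
\end{equation}
By \eqref{eq:char} and \eqref{eq:F}, the functions $F_\kappa$ and $\varphi_\kappa$ are bounded by $\kappa^{-1}$, are Lipschitz with constant $C\kappa^{-2}$, and are holomorphic in the interiors of their domains. By \eqref{eq:neg},
\begin{equation}\label{eq:phik}
\sup_{\mathcal{K}}|\varphi_\kappa-\varphi|\leq C\kappa^{1/4}.
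\end{equation}

\begin{proposition}\label{prop:fixed}
The map $\varphi$ has exactly one fixed point $y_E\in\mathcal{K}$. It is an interior point, and $|y-y_E|\leq C|y-\varphi(y)|$ for all $y\in\mathcal{K}$.
\end{proposition}

\begin{proof}
By \eqref{eq:neg} and \eqref{eq:phik}, $\varphi$ is bounded and continuous on $\mathcal{K}$ and holomorphic in its interior. Brouwer's theorem gives a fixed point. Suppose that $E>0$, the other case being symmetric. We always have $\P\{\Sigma_y>-E\}>0$, so any fixed point has $a_->0$. Then $\P\{\Sigma_y<-E\}>0$, and so $a_+>0$.

For the same reason $\varphi$ maps the open sector into itself. Being bounded, it is not an automorphism of the sector. The Schwarz lemma now shows that the fixed point is unique and that $|\varphi'(y_E)|<1$. This gives the inequality near $y_E$. For large $y$ it holds because $\varphi$ is bounded, and elsewhere it holds by compactness.
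\end{proof}

\subsection*{The mobility edge}

Let $\varrho(E)>0$ be the density of $\Sigma_{y_E}$ at the point $-E$, and let $m_\pm=\E(R_{y_E})_\pm^\alpha\in(0,\infty)$. To an exponent $s\in(\alpha,1]$ we always associate
\[
\gamma=\frac{s-\alpha}{2},\qquad\beta=\frac{s+\alpha}{2}.
\]
Let $\Lambda_s$ be the Perron eigenvalue of the positive matrix
\[
T_s=\frac\alpha2\begin{pmatrix}
m_+\mathrm{B}(\gamma,1-\beta)&m_-\mathrm{B}(\gamma,\alpha)+m_+\mathrm{B}(1-\beta,\alpha)\\
m_+\mathrm{B}(\gamma,\alpha)+m_-\mathrm{B}(1-\beta,\alpha)&m_-\mathrm{B}(\gamma,1-\beta)
\end{pmatrix},
\]
and let $(\ell_+,\ell_-)$ be a positive right eigenvector. The number $\Lambda_s$ is continuous in $s$. We define $\Lambda(E)=\Lambda_1$. With $m=m_++m_-$ and $t_\alpha=\sin(\pi\alpha/2)$, the reflection formula gives
\begin{equation}\label{eq:Lambda}
\Lambda(E)=\frac{\Gamma(1+\alpha)\Gamma(\frac{1-\alpha}2)^2\cos\frac{\pi\alpha}2}{2\pi}
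\left(t_\alpha m+\sqrt{m^2+t_\alpha^2(m_+-m_-)^2}\right).
\end{equation}
This is the function denoted by $\lambda(E,\alpha)$ in \cite{ABL}. The reduction to a $2\times2$ matrix by means of a power weight comes from \cite{TBT,ABL}.

\subsection*{Complex self-energies}

The matrix $T_s$ describes real resolvent entries. To compare complex entries with real ones we use the Cauchy projection, a device known from the Anderson model on trees \cite{MD,Bap}. Let $\tau$ be an independent standard Cauchy variable, and put $w^\tau=\re w+\tau\im w$ for $w\in\Hb$. Taking arguments in $[0,\pi]$, we have by residues
\begin{equation}\label{eq:cauchy}
\E e^{itw^\tau}=e^{itw}\quad(t>0),\qquad\E(w^\tau)^{-p}=w^{-p}\quad(w\neq0,\ 0<p<1).
\end{equation}
Multiplying the second identity by $e^{i\pi p/2}$ and taking real parts gives
\begin{equation}\label{eq:proj}
|w|^{-p}\leq\E|w^\tau|^{-p}\leq C|w|^{-p}.
\end{equation}
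For $0\leq\vartheta\leq\pi$ and $0<p<1$ let
\[
\omega_p(\vartheta)=\frac{\ell_+\sin p(\pi-\vartheta)+\ell_-\sin p\vartheta}{\sin p\pi}.
\]
On $\Hb\setminus\{0\}$ define
\[
\Theta(\xi)=|\xi|^{-\gamma}\omega_\gamma(\arg\xi),\qquad
U(w)=|w|^{-s}\Theta(-1/w)=|w|^{-\beta}\omega_\gamma(\pi-\arg w),
\]
and set $U(0)=\infty$. These functions are continuous and comparable to $|\xi|^{-\gamma}$ and $|w|^{-\beta}$, respectively.

\begin{proposition}\label{prop:complex}
Let $\Sigma$ take values in $\Hb$, and suppose that $\E e^{it\Sigma}=\E e^{it\Sigma_{y_E}}$ for all $t>0$. Then for every $\zeta\in\Hb\setminus\{0\}$,
\[
\frac\alpha2\int_0^\infty v^{\gamma-1}\,\E U(E+\Sigma+v\zeta)\,dv\leq\Lambda_s\Theta(\zeta).
\]
\end{proposition}

\begin{proof}
First let $\Sigma=\Sigma_{y_E}$ and $\zeta=1$, and write $x=E+\Sigma$. The integral of $v^{\gamma-1}U(x+v)$ over $v>0$ equals
\[
|x|^{-\alpha}\mathrm{B}(\gamma,\alpha)\ell_-\ \text{ if }x>0,\qquad
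|x|^{-\alpha}\left(\mathrm{B}(\gamma,1-\beta)\ell_++\mathrm{B}(1-\beta,\alpha)\ell_-\right)\ \text{ if }x<0.
\]
Taking expectations produces the first row of $T_s$, so the assertion holds with equality. The case $\zeta=-1$ produces the second row, and scaling gives equality for all real $\zeta\neq0$.

Since $x\cot x$ decreases on $(0,\pi)$, the ratio $\sin p\vartheta/\sin p\pi$ is nondecreasing in $p$. Hence $U(w)\leq|w|^{-\beta}\omega_\beta(\pi-\arg w)$, with equality for real $w$. The right side is a linear combination of $\re w^{-\beta}$ and $\im w^{-\beta}$, so \eqref{eq:cauchy} gives $U(w)\leq\E U(w^\tau)$. Similarly $\Theta(\zeta)=\E\Theta(\zeta^\tau)$.

Let $\tau'$ be another independent Cauchy variable. Then $(E+\Sigma+v\zeta)^\tau$ has the law of $E+\Sigma^\tau+v\zeta^{\tau'}$. By \eqref{eq:cauchy}, $\Sigma^\tau$ has the law of $\Sigma_{y_E}$. The real case therefore bounds our integral by $\Lambda_s\E\Theta(\zeta^{\tau'})=\Lambda_s\Theta(\zeta)$.
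\end{proof}

\section{Random rows}\label{sec:rows}

For $n\leq N$ let $H_n$ be the upper left $n\times n$ corner of $H$, and write
\[
H_n=\begin{pmatrix}H'&h\\h^\T&h_0\end{pmatrix},\qquad H'=H_{n-1}.
\]
We denote by $\E'$ and $\P'$ expectation and probability over $(h,h_0)$ with $H'$ fixed. For $z=E+i\eta$ with $\eta>0$, let $G=(H_n-z)^{-1}$ and $G'=(H'-z)^{-1}$. The Schur complement formula and the spectral theorem give
\begin{equation}\label{eq:schur}
\begin{gathered}
G_{nn}=-\frac1{z-h_0+h^\T G'h},\qquad Ge_n=G_{nn}(e_n-G'h),\\
\eta\|Ge_j\|^2=\im G_{jj}.
\end{gathered}
\end{equation}
We represent the coordinates of $h$ as $h_j=d_jg_j$, where the pairs $(N^{1/\alpha}d_j,g_j)$ are independent copies of $(d,g)$. We have $N\P\{|h_j|>t\}\leq Ct^{-\alpha}$, and the function $1\wedge x$ is subadditive on $[0,\infty)$. Since $\alpha<1$, it follows that
\begin{equation}\label{eq:linear}
\E\Big[1\wedge\sum_j(a_j|h_j|)^k\Big]\leq\frac CN\sum_ja_j^\alpha\qquad(a_j\geq0,\ k=1,2).
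\end{equation}
The same holds with $d_j$ in place of $|h_j|$.

\subsection*{Quadratic forms}

The next proposition plays the role of the bounded density assumed in \cite{BBP}. Gaussian representations of stable quadratic forms were used for other purposes in \cite{BG}. We write $\E_g$ for expectation over $g=(g_j)$ alone.

\begin{proposition}\label{prop:form}
Let $B$ be a real symmetric matrix and $Q=h^\T Bh$. There is a function $r\geq1$ of $(d_j)$, with $\E[r^2\mid d_j]\leq C$ for every $j$, which has the following property. Let $P$ be either the constant $1$ or a nonnegative quadratic form in $g$ with mean $1$. Then the probability measure $\E_g[P;Q\in dx]$
\begin{enumerate}[(a)]
\item has on $\R\setminus\{0\}$ a locally Lipschitz density, which is bounded by $Cr/|x|$ and has derivative bounded by $Cr^2/x^2$;
\item gives mass at most $C\left(t/(d_j^2|B_{jj}|)\right)^{1/2}$ to any interval of length $t$, for every $j$.
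\end{enumerate}
The constants depend only on $\alpha$.
\end{proposition}

\begin{proof}
We may assume $B\neq0$. Let $\mu_1,\mu_2,\dots$ be the eigenvalues of $A=(d_jB_{jk}d_k)$ in order of decreasing modulus, and put
\begin{equation}\label{eq:r}
r=\max_{i\leq5,\ \mu_i\neq0}\ \frac1{|\mu_i|}\sum_{k\geq i}|\mu_k|.
\end{equation}
The $i$th exterior power of $A$ has operator norm $|\mu_1\cdots\mu_i|$ and trace norm at least $|\mu_1\cdots\mu_{i-1}|\sum_{k\geq i}|\mu_k|$. Its entries are the minors $\det A_{IJ}$ of order $i$. The $i$th ratio in \eqref{eq:r} is therefore at most
\[
\sum_{I,J}|\det A_{IJ}|\Big/\max_{I,J}|\det A_{IJ}|.
\]
Since $\det A_{IJ}=\det B_{IJ}\prod_{j\in I}d_j\prod_{j\in J}d_j$, Proposition~\ref{prop:summax} gives the moment bound on $r$.

Given $(d_j)$, rotate $g$ so that $Q=\sum_k\mu_kg_k^2$. For $P=1$, part (a) is Proposition~\ref{prop:gauss}. Part (b) follows by integrating over $g_1$ alone, because $|\mu_1|\geq|A_{jj}|$.

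If $P$ is a quadratic form, its mixed terms contribute nothing, by the symmetries $g_k\mapsto-g_k$. We may thus take $P=g_k^2$. This weight turns the $\chi^2_1$ law of $g_k^2$ into the $\chi^2_3$ law, which amounts to listing $\mu_k$ three times. Doing so multiplies $r$ by at most $3$ and does not change $|\mu_1|$.
\end{proof}

\begin{proposition}\label{prop:moments}
Uniformly in $H'$ and $\eta$, we have $\E'|G_{nn}|^p\leq C$ for $0<p<1$. If $\alpha<s<1$ and $\gamma<p<1-\gamma$, then also
\begin{equation}\label{eq:crude}
N\,\E'\left[|h_j|^s|G_{nn}|^p\right]\leq C|G'_{jj}|^{-\gamma},\qquad1\leq j<n.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:proj}, $|G_{nn}|^p$ is at most the mean over $\tau$ of $|x+Q|^{-p}$, where
\[
x=(z-h_0)^\tau,\qquad Q=h^\T Bh,\qquad B=\re G'+\tau\im G'.
\]
By Proposition~\ref{prop:form}(a) and \eqref{eq:neg}, the mean of $|x+Q|^{-p}$ over $h$ is at most $C|x|^{-p}$. Averaging over $\tau$ gives $C|z-h_0|^{-p}$, which has bounded mean by \eqref{eq:q} and \eqref{eq:neg}.

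For \eqref{eq:crude}, fix $\tau$, $h_0$ and $d_j$, and put $a=|x|/(d_j^2|B_{jj}|)$. Since $|g_j|^s\leq1+g_j^2$, Proposition~\ref{prop:form} gives
\[
\E\left[|g_j|^s;\,|x+Q|\leq t|x|\ \big|\ d_j\right]\leq C\min\{1,t,(at)^{1/2}\}.
\]
Choose $\kappa$ with $\gamma<\kappa<p\wedge(1-p)$. Integrate against $t^{-p-1}dt$, splitting the range at $a$ and $1/a$ when $a<1$. The result is
\[
\E\left[|g_j|^s|x+Q|^{-p}\ \big|\ d_j\right]\leq C|x|^{-p}(1\wedge a^\kappa).
\]
Now multiply by $Nd_j^s$ and sum over dyadic ranges of $d_j$. Since $N\P\{d_j>t\}\leq Ct^{-\alpha}$ and $0<s-\alpha<2\kappa$, we obtain $C|x|^{\gamma-p}|B_{jj}|^{-\gamma}$. By H\"older's inequality and \eqref{eq:proj}, the mean of this over $\tau$ is at most $C|z-h_0|^{\gamma-p}|G'_{jj}|^{-\gamma}$. Finally we average over $h_0$ as before.
\end{proof}

\subsection*{The density of states}

For real $x$ outside the spectrum of $H'$ put
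\[
u(x)=(H'-x)^{-1}h,\qquad Q(x)=h^\T u(x),\qquad S(x)=x+Q(x).
\]
Then $S'(x)=1+\|u(x)\|^2$, and $S$ maps each component of the complement of its poles onto $\R$. Let $\nu$ be the spectral measure of $H_n$ at $e_n$. By \eqref{eq:schur}, it puts mass $1/S'(x)$ at each solution of $S(x)=h_0$. Changing variables from $h_0$ to $x$ gives the spectral averaging formula (compare \cite{SW})
\begin{equation}\label{eq:average}
\E'\int f(x,h)\,\nu(dx)=\int\E'\left[f(x,h)\,q(S(x))\right]dx,\qquad f\geq0.
\end{equation}

Let $Q$ and $P$ be as in Proposition~\ref{prop:form}. Using part (a) on $\{|Q|\geq|x|/2\}$ and \eqref{eq:q} on the complement, we find that $\E_g[Pq(x+Q)]\leq Cr/|x|$. In particular the density of $h_0-Q$ satisfies
\begin{equation}\label{eq:dens}
\E\,q(x+Q)\leq C/|x|.
\end{equation}
If $A$ is any complex matrix, then $\|Ah\|^2$ is a nonnegative quadratic form in $g$ with mean $\sum_jd_j^2\|Ae_j\|^2$. Hence
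\[
\E_g\left[q(x+Q);\,\|Ah\|\geq t\right]\leq\frac{Cr}{|x|}\Big(1\wedge t^{-2}\sum_jd_j^2\|Ae_j\|^2\Big).
\]
The Cauchy-Schwarz inequality and \eqref{eq:linear} now give
\begin{equation}\label{eq:palm}
\E\left[q(x+Q);\,\|Ah\|\geq t\right]\leq\frac C{|x|}\Big(\frac1{Nt^\alpha}\sum_j\|Ae_j\|^\alpha\Big)^{1/2}.
\end{equation}
Finally, the law of $H_n$ is invariant under permutations of the indices. So \eqref{eq:average} and \eqref{eq:dens} yield a Wegner estimate on all scales:
\begin{equation}\label{eq:wegner}
\E\,\#\{\text{eigenvalues of $H_n$ in $I$}\}=n\,\E\nu(I)\leq Cn\int_I\frac{dx}{|x|}.
\end{equation}

\section{The Poisson Convergence}\label{sec:poisson}

The spectrum near $E$ is described by the empirical process
\[
\mathcal{N}_N=\sum_{i=1}^N\delta_{N(\lambda_i-E)}.
\]
Fix a finite union $J$ of bounded intervals, of total length $|J|>0$, and set
\[
I=E+N^{-1}J,\qquad W=\mathcal{N}_N(J),\qquad\mu=\varrho(E)|J|.
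\]
Thus $W$ counts the eigenvalues of $H$ in $I$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $0<\alpha<1$, and let $E\neq0$ satisfy $\Lambda(E)<1$. There are constants $C,c>0$, depending only on $\alpha$, $E$ and $J$, such that the following hold for all $N$.
\begin{enumerate}[(a)]
\item $\|\mathscr{L}(W)-\Poi(\mu)\|_{TV}\leq CN^{-c}$ and $|\E W-\mu|\leq CN^{-c}$.
\item For every $t\in(0,1)$,
\[
\E\sum_{i:\,\lambda_i\in I}\ \sum_{j:\,|\psi_i(j)|\leq t}\psi_i(j)^2\leq C\left(t^{\alpha/2}+N^{-c}\right).
\]
\end{enumerate}
\end{theorem}

By Kallenberg's theorem \cite[Appendix]{LLR}, point processes on $\R$ converge in law to a Poisson process if, on finite unions of bounded intervals, their means and their void probabilities converge to those of that process. Part (a) therefore shows that \emph{$\mathcal{N}_N$ converges in law to the Poisson process of intensity $\varrho(E)$}.

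A unit vector has at most $t^{-2}$ coordinates of modulus larger than $t$. So part (b) says that, with probability close to one, every eigenvector in the window has nearly all of its mass on a number of coordinates which does not grow with $N$.

As a concrete case, consider large energies. By \eqref{eq:neg} we have $m_\pm\leq C|E|^{-\alpha}$, with $C$ depending only on $\alpha$. Then \eqref{eq:Lambda} gives $\Lambda(E)\leq C|E|^{-\alpha}$. For each $\alpha\in(0,1)$ the theorem thus applies to all $E$ outside a bounded interval. Together with \cite{ALY}, this shows that for all but countably many $\alpha\in(0,1)$ the same matrix has GOE statistics at small energies and Poisson statistics at large ones.

\section{Convergence Rates}\label{sec:rates}

We use the Chen-Stein method in the following form; see \cite[Section 1.1]{BHJ}.

\begin{theorem}\label{thm:stein}
If $W$ is an integrable random variable with values in $\{0,1,2,\dots\}$ and $\mu>0$, then
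\[
\|\mathscr{L}(W)-\Poi(\mu)\|_{TV}\leq\sup_{\|f\|_\infty\leq1}\left|\E[Wf(W)-\mu f(W+1)]\right|.
\]
\end{theorem}

From now on $\Lambda(E)<1$, and we may assume that $N$ is large. Take $n=N$ in Section~\ref{sec:rows}, and let $W'$ count the eigenvalues of $H'=H_{N-1}$ in $I$. In analogy with \cite{AGG,BBP}, define
\begin{align*}
b_1&=\P\{W\neq W'\},\\
b_2&=N\,\E[\nu(I);\,W\neq W'+1],\\
b_3&=\E\left|N\,\E'\nu(I)-\mu\right|.
\end{align*}
Permutation invariance gives $\E[Wf(W)]=N\E[\nu(I)f(W)]$. On the right side, replace $W$ by $W'+1$, condition on $H'$, and then replace $W'$ by $W$. For $\|f\|_\infty\leq1$ this gives
\begin{equation}\label{eq:stein}
\left|\E[Wf(W)-\mu f(W+1)]\right|\leq2\mu b_1+2b_2+b_3.
\end{equation}

\begin{lemma}\label{lem:bounds}
We have $b_1+b_2+b_3\leq CN^{-c}$. Moreover, for $t\in(0,1)$,
\begin{equation}\label{eq:loc}
N\,\E\,\nu\{x\in I:S'(x)\geq t^{-2}\}\leq C\left(t^{\alpha/2}+N^{-c}\right).
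\end{equation}
\end{lemma}

The proof of Lemma~\ref{lem:bounds} is given at the end of the section. It needs information on the resolvent slightly above the scale of the level spacing. Since $\Lambda_s$ is continuous in $s$, we can fix $\theta\in(0,1/4)$ such that
\[
1-3\theta>\alpha,\qquad\Lambda_{1-3\theta}<1,\qquad\Lambda_{1-\theta}<1.
\]
Set
\[
\eps=\theta/8,\qquad\eta=N^{-1+\eps},\qquad z=E+i\eta.
\]
For a real symmetric matrix $A$ of order at most $N$, with resolvent $G=(A-z)^{-1}$, define
\begin{gather*}
y(A)=\frac1N\sum_j(-iG_{jj})^\sigma\in\mathcal{K},\qquad M(A)=\frac1N\sum_j|G_{jj}|^{1/2},\\
\Delta(A)=|y(A)-y_E|+N^{-\eps/4}M(A),\\
\mathcal{X}(A)=\frac1N\sum_j\|Ge_j\|^\alpha,\qquad\mathcal{Y}(A)=\frac1N\sum_j\|\eta G^2e_j\|^\alpha.
\end{gather*}

\begin{lemma}\label{lem:resolvent}
For some $c>0$, the event $\mathcal{G}=\{\Delta(H_{N-1})\leq N^{-c}\}$ has probability at least $1-CN^{-c}$, and
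\[
\E[\mathcal{X}(H_{N-1});\mathcal{G}]\leq C,\qquad\E[\mathcal{Y}(H_{N-1});\mathcal{G}]\leq CN^{-4\eps\alpha}.
\]
\end{lemma}

Theorem~\ref{thm:main}(a) follows from Theorem~\ref{thm:stein}, inequality \eqref{eq:stein} and Lemma~\ref{lem:bounds}; for the mean, take $f=1$. Since $\psi_i(N)^2=1/S'(\lambda_i)$ almost surely, part (b) follows from \eqref{eq:loc} and permutation invariance. It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:resolvent}]
In this proof $n$ varies, and $G,G'$ are as in Section~\ref{sec:rows}.

\smallskip
\emph{Step 1: the effect of one row.}
With the convention $G'_{nn}=0$, we have $G_{jj}-G'_{jj}=G_{jn}^2/G_{nn}$ for all $j\leq n$. By \eqref{eq:schur}, $\sum_j|G_{jj}-G'_{jj}|\leq1/\eta$. H\"older continuity of the powers and Jensen's inequality give the deterministic bound
\begin{equation}\label{eq:rank}
|y(H_n)-y(H_{n-1})|+|\Delta(H_n)-\Delta(H_{n-1})|\leq C(N\eta)^{-\sigma}=CN^{-\eps\sigma}.
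\end{equation}

Suppose now that $M(H')\leq N^{\eps/4}$. By \eqref{eq:schur} and the Cauchy-Schwarz inequality,
\[
N^{-2}\sum_{j,k}|G'_{jk}|\leq(N\eta)^{-1/2}M(H')\leq N^{-\eps/4}.
\]
Let $\tilde h$ be an independent copy of $h$, and let $T=N^{\eps/16}$. With probability at least $1-CT^{-\alpha}$, all coordinates of $h$ and $\tilde h$ have modulus at most $T$. Also $\E[|h_j|;|h_j|\leq T]\leq CT/N$. Averaging over $h$ and $\tilde h$, we obtain
\begin{equation}\label{eq:off}
\E'\Big[1\wedge\Big(\sum_{j\neq k}|G'_{jk}h_jh_k|+\sum_{j,k}|G'_{jk}h_j\tilde h_k|\Big)\Big]\leq CN^{-c}.
\end{equation}
For $t>0$ put $\zeta_j=\Gamma(1-\sigma)t^\sigma(-iG'_{jj})^\sigma/N$, so that $\re\zeta_j\geq0$. By \eqref{eq:mix},
\[
\E'e^{itG'_{jj}h_j^2}=\E\exp\left(-\zeta_j|g_j|^\alpha/\E|g_j|^\alpha\right)=e^{-\zeta_j}+O(|\zeta_j|^2).
\]
Here $\sum_j|\zeta_j|^2\leq Ct^\alpha/(N\eta)$. Multiply over $j$, and use \eqref{eq:off} together with the fact that $e^{itw}$ is bounded and $t$-Lipschitz on $\Hb$. This gives
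\begin{equation}\label{eq:Qchar}
\left|\E'e^{ith^\T G'h}-\exp\left(-\Gamma(1-\sigma)t^\sigma y(H')\right)\right|\leq C(1+t)N^{-c},\qquad t>0.
\end{equation}

\smallskip
\emph{Step 2: the probability of $\mathcal{G}$.}
Let $n=N-1$ and $w_j=-1/G_{jj}$, so that $y(H_n)=N^{-1}\sum_jF_0(w_j)$. For $\kappa\in(0,1)$ put
\[
Z_j=F_\kappa(w_j)-\varphi_\kappa(y(H_n)),\qquad Z=\frac1n\sum_{j=1}^nZ_j.
\]
By \eqref{eq:F}, \eqref{eq:phik} and Proposition~\ref{prop:moments},
\begin{equation}\label{eq:approx}
\E|y(H_n)-\varphi(y(H_n))|\leq\E|Z|+C\kappa^{1/4}+C/N.
\end{equation}
By symmetry, $\E|Z|^2\leq|\E Z_n\overline{Z_{n-1}}|+C\kappa^{-2}/N$.

Let $G''=(H_{n-2}-z)^{-1}$. In this step $h$ and $\tilde h$ denote the first $n-2$ coordinates of columns $n$ and $n-1$. The Schur formula for the last $2\times2$ block reads
\[
w_n=z-H_{nn}+h^\T G''h-\frac{(H_{n,n-1}-h^\T G''\tilde h)^2}{z-H_{n-1,n-1}+\tilde h^\T G''\tilde h}.
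\]
Proposition~\ref{prop:moments} shows that the reciprocal of the denominator has a bounded moment of order $1/2$. It also shows that $M(H_{n-2})\leq N^{\eps/4}$ with probability at least $1-CN^{-\eps/4}$. Hence \eqref{eq:off}, applied to $H_{n-2}$, gives
\[
\E\left[1\wedge|w_n-E-h^\T G''h|\right]\leq CN^{-c}.
\]
The same holds for $w_{n-1}$ and $\tilde h$.

In view of \eqref{eq:rank}, we may therefore replace $Z_n$ in $\E Z_n\overline{Z_{n-1}}$ by
\[
F_\kappa(E+h^\T G''h)-\varphi_\kappa(y(H_{n-2})),
\]
and $Z_{n-1}$ by the same expression with $\tilde h$, at a cost of $C\kappa^{-3}N^{-c}$. Given $H_{n-2}$, the new variables are independent. When $M(H_{n-2})\leq N^{\eps/4}$, their conditional means are $O(\kappa^{-2}N^{-c})$ by \eqref{eq:F} and \eqref{eq:Qchar}. Thus $\E|Z|^2\leq C\kappa^{-4}N^{-c}$.

Take $\kappa$ to be a sufficiently small negative power of $N$. Then \eqref{eq:approx} and Proposition~\ref{prop:fixed} give $\E|y(H_n)-y_E|\leq CN^{-c}$. Since $\E M(H_n)\leq C$, Markov's inequality proves the first assertion of the lemma.

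\smallskip
\emph{Step 3: contraction.}
Let $s\in\{1-3\theta,1-\theta\}$ and fix $\Lambda'\in(\Lambda_s,1)$. We claim that there is $\delta\in(0,1)$ such that, for all large $N$, all $n\leq N$ and every value of $H'$ with $\Delta(H')\leq\delta$,
\begin{equation}\label{eq:contract}
N\,\E'\left[|h_j|^s|G_{nn}|^s\Theta(G_{nn})\right]\leq\Lambda'\Theta(G'_{jj}),\qquad1\leq j<n.
\end{equation}
Otherwise there is a sequence of counterexamples along which $N\to\infty$ and $\Delta(H')\to0$. Write $\xi=G'_{jj}$, and pass to a subsequence on which $\xi/|\xi|\to\zeta\in\Hb$. With $v=|\xi|^{1/2}h_j$ and $w=-1/G_{nn}$, we have
\[
w=E+\Sigma'+\frac{\xi}{|\xi|}v^2+V_0+V_1v,
\]
where
\begin{gather*}
\Sigma'=\sum_{k\neq j}G'_{kk}h_k^2,\qquad V_1=2|\xi|^{-1/2}\sum_{k\neq j}G'_{jk}h_k,\\
V_0=i\eta-h_0+\sum_{k,l\neq j,\ k\neq l}G'_{kl}h_kh_l.
\end{gather*}
The triple $(\Sigma',V_0,V_1)$ is independent of $v$.

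By \eqref{eq:off}, $V_0\to0$ in probability. By \eqref{eq:schur}, $N^{-1}\sum_k|G'_{jk}|^2/|\xi|\leq(N\eta)^{-1}$, so \eqref{eq:linear} shows that $V_1\to0$ in probability. Since $N^{-1}\sum_k|G'_{kk}|^\sigma\leq C\re y(H')\leq C$, inequality \eqref{eq:linear} also shows that $\Sigma'$ is tight. Pass to a subsequence on which it converges in law to some $\Sigma$ with values in $\Hb$. As $|\xi|\leq N$, the term $\xi h_j^2$ tends to zero in probability. Hence \eqref{eq:off} and \eqref{eq:Qchar} show that $\Sigma$ satisfies the hypothesis of Proposition~\ref{prop:complex}.

Consider the symmetric measure $\Pi_N=N|\xi|^{-\sigma}\mathscr{L}(v)$. Since $N^{1/\alpha}|\xi|^{-1/2}\to\infty$, we have $\Pi_N\{|v|>t\}\to t^{-\alpha}$ for each $t>0$. Thus $\Pi_N$ converges vaguely on $\R\setminus\{0\}$ to $\frac\alpha2|v|^{-1-\alpha}dv$. The left side of \eqref{eq:contract}, multiplied by $|\xi|^\gamma$, equals
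\begin{equation}\label{eq:integral}
\int|v|^s\,\E'[U(w)\mid v]\,\Pi_N(dv).
\end{equation}
In the same notation, \eqref{eq:crude} says that $\int|v|^{s'}\E'[|w|^{-p}\mid v]\,\Pi_N(dv)\leq C$ for each $(s',p)$ close to $(s,\beta)$. Here we use that $\gamma<\beta<1-\gamma$. Consequently the region where $|v|\notin[1/T,T]$ or $|w|<1/T$ contributes at most $CT^{-c}$ to \eqref{eq:integral}.

Remove this region by a continuous cutoff, let $N\to\infty$, and then let $T\to\infty$. The upper limit of \eqref{eq:integral} is at most
\[
\frac\alpha2\int_\R|v|^{s-1-\alpha}\,\E U(E+\Sigma+\zeta v^2)\,dv\leq\Lambda_s\Theta(\zeta),
\]
by Proposition~\ref{prop:complex}. On the other hand, $|\xi|^\gamma\Lambda'\Theta(\xi)\to\Lambda'\Theta(\zeta)>\Lambda_s\Theta(\zeta)$. This contradiction proves the claim. We fix one $\delta$ which works for both values of $s$.

\smallskip
\emph{Step 4: fractional moments.}
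We iterate \eqref{eq:contract} in the manner of \cite{AM}. Let $L=\lceil\log^2N\rceil$ and
\[
\mathcal{G}_k=\Big\{\Delta(H_{N-k})\leq\delta\Big(\frac12+\frac k{4L}\Big)\Big\},\qquad1\leq k\leq2L.
\]
For large $N$ we have $\mathcal{G}\subseteq\mathcal{G}_1\subseteq\dots\subseteq\mathcal{G}_{2L}$, by \eqref{eq:rank}. Each $\mathcal{G}_k$ is invariant under permutations of the indices of $H_{N-k}$. With $n=N-k$ put
\[
\Phi_k(s)=\E\left[\|Ge_n\|^s\Theta(G_{nn});\mathcal{G}_k\right],
\]
where $\Theta$ is the weight belonging to $s$. By \eqref{eq:schur},
\[
\|Ge_n\|^s\leq|G_{nn}|^s\Big(1+\sum_j|h_j|^s\|G'e_j\|^s\Big).
\]
Enlarge $\mathcal{G}_k$ to $\mathcal{G}_{k+1}$, which depends only on $H'$. Proposition~\ref{prop:moments}, inequality \eqref{eq:contract} and symmetry then give
\[
\Phi_k(s)\leq C+\Lambda'\Phi_{k+1}(s),\qquad k<2L.
\]
We always have $\|Ge_n\|^s|G_{nn}|^{-\gamma}\leq\eta^{-s/2}|G_{nn}|^\sigma\leq N$, so $\Phi_{2L}(s)\leq CN$. It follows that $\Phi_k(s)\leq C$ for $k\leq L$ and for both values of $s$.

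Now let $s=1-3\theta$ and
\[
\Psi_k=\E\left[\|\eta G^2e_n\|^s\Theta(G_{nn});\mathcal{G}_k\right]\leq\Phi_k(s).
\]
Differentiate the formula for $Ge_n$ in $z$, and use $|(G^2)_{nn}|\leq\|Ge_n\|^2$. This gives
\[
\|\eta G^2e_n\|\leq a\|Ge_n\|+|G_{nn}|\sum_j|h_j|\,\|\eta(G')^2e_j\|,\qquad
a=\frac{\eta\|Ge_n\|^2}{|G_{nn}|}\leq1.
\]
Since $\theta\leq s$, we have $a^s\leq a^\theta$, and so
\[
(a\|Ge_n\|)^s|G_{nn}|^{-\gamma}\leq\eta^\theta\|Ge_n\|^{s+2\theta}|G_{nn}|^{-\gamma-\theta}.
\]
The exponents on the right are exactly those which belong to $s+2\theta=1-\theta$. Hence
\[
\Psi_k\leq C\eta^\theta\Phi_k(1-\theta)+\Lambda'\Psi_{k+1},\qquad k<L,
\]
and therefore $\Psi_1\leq C\eta^\theta$.

Finally, every $x\geq0$ satisfies $x^\alpha=(x^s|G_{nn}|^{-\gamma})^{\alpha/s}(|G_{nn}|^\sigma)^{1-\alpha/s}$. By H\"older's inequality, Proposition~\ref{prop:moments} and symmetry, the two expectations in the lemma are at most $C\Phi_1(s)^{\alpha/s}$ and $C\Psi_1^{\alpha/s}$. Since $\eta^{\theta\alpha/s}\leq N^{-\theta\alpha/2}=N^{-4\eps\alpha}$, the proof is complete.
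\end{proof}

\subsection*{Proof of Lemma~\ref{lem:bounds}}

We return to $n=N$. Call a real number \emph{regular} if its distance from the spectrum of $H'$ is at least $N^{-1-\eps}$. By \eqref{eq:wegner}, a given point of $\overline I$ fails to be regular with probability at most $CN^{-\eps}$. Let $\mathcal{A}$ be the event, depending only on $H'$, that $\mathcal{G}$ occurs, all endpoints of $I$ are regular, and
\[
\mathcal{X}(H')\leq N^{\alpha/16},\qquad\mathcal{Y}(H')\leq N^{-3\eps\alpha}.
\]
Lemma~\ref{lem:resolvent} gives $\P(\mathcal{A}^c)\leq CN^{-c}$. Let $\mathcal{B}$ be the event that
\[
\|G'h\|\leq N^{1/8}\quad\text{and}\quad12N^{2\eps}\|\eta(G')^2h\|\leq1.
\]
On $\mathcal{A}$, inequalities \eqref{eq:linear} and \eqref{eq:palm} give, for every regular $x\in I$,
\begin{equation}\label{eq:B}
\P'(\mathcal{B}^c)+\E'[q(S(x));\mathcal{B}^c]\leq CN^{-c}.
\end{equation}
We combine this with \eqref{eq:average}, using \eqref{eq:dens} when $\mathcal{A}$ fails or $x$ is not regular. Since $N|I|=|J|$, we obtain
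\begin{equation}\label{eq:bad}
N\,\E\,\nu\{x\in I:\ x\text{ is not regular, or }\mathcal{A}\cap\mathcal{B}\text{ fails}\}\leq CN^{-c}.
\end{equation}

Let $x\in\overline I$ be regular. Then $|x-z|\leq2\eta$, and the operator $(H'-x)^{-1}(H'-z)$ has norm at most $3N^{2\eps}$. The resolvent identity gives
\begin{align*}
u(x)-G'h&=(x-z)(H'-x)^{-1}(H'-z)(G')^2h,\\
Q(x)-h^\T G'h&=(x-z)\,u(x)^\T G'h.
\end{align*}
On $\mathcal{B}$ we therefore have
\begin{equation}\label{eq:close}
\|u(x)-G'h\|\leq\tfrac12,\qquad|Q(x)-h^\T G'h|\leq CN^{-1/2}.
\end{equation}

We first bound $b_1$. Let $x'$ be a regular point with $S(x')\neq h_0$. The Schur complement of $H'-x'$ in $H-x'$ is $h_0-S(x')$. So $x'$ is not an eigenvalue of $H$, and Sylvester's law of inertia gives
\begin{equation}\label{eq:inertia}
\#\{i:\lambda_i<x'\}=\#\{\text{eigenvalues of $H'$ below $x'$}\}+\mathbf{1}\{S(x')>h_0\}.
\end{equation}
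On $\mathcal{A}\cap\mathcal{B}$, the values of $S$ at the endpoints of $I$ differ by at most $CN^{-1/2}$, by \eqref{eq:close}. Fix one endpoint $x'$. On this event, $W\neq W'$ then forces $|h_0-Q(x')-x'|\leq CN^{-1/2}$. By \eqref{eq:dens}, this has probability at most $CN^{-1/2}$. Hence $b_1\leq CN^{-c}$.

Next we bound $b_2$. Suppose that $\mathcal{A}\cap\mathcal{B}$ occurs and that $H$ has a regular eigenvalue $x$ in the interior of $I$. Then $S(x)=h_0$, and for each endpoint $x'$ of $I$,
\[
S(x')-h_0=(x'-x)\left(1+u(x')^\T u(x)\right).
\]
The vectors $u(x)$ and $u(x')$ are real, so \eqref{eq:close} gives
\[
u(x')^\T u(x)\geq-\tfrac14\|u(x')-u(x)\|^2\geq-\tfrac14.
\]
The indicator in \eqref{eq:inertia} is thus $\mathbf{1}\{x<x'\}$ at every endpoint, which means that $W=W'+1$. Almost surely no endpoint is an eigenvalue, so \eqref{eq:bad} gives $b_2\leq CN^{-c}$.

We turn to $b_3$. By \eqref{eq:average},
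\begin{equation}\label{eq:b3}
b_3\leq N\int_I\E\left|\E'q(S(x))-\varrho(E)\right|dx.
\end{equation}
By \eqref{eq:dens}, the cases in which $\mathcal{A}$ fails or $x$ is not regular contribute at most $CN^{-c}$. Fix $H'$ in $\mathcal{A}$ and a regular $x\in I$. Let $\varrho_x$ be the density of $Q(x)$ under $\P'$. By Proposition~\ref{prop:form}(a), $\varrho_x$ is bounded and Lipschitz within distance $|E|/2$ of $-E$, with constants that do not depend on $H'$, $x$ or $N$. By \eqref{eq:q}, both the supremum and the integral of $q$ outside $[-N^{-1/4},N^{-1/4}]$ are $O(N^{-1/2})$. It follows that
\[
\E'q(S(x))=\varrho_x(-E)+O(N^{-1/4}).
\]
Since $|y(H')-y_E|\leq N^{-c}$, the estimates \eqref{eq:Qchar}, \eqref{eq:B} and \eqref{eq:close} give
\[
\left|\E'e^{itQ(x)}-\E e^{it\Sigma_{y_E}}\right|\leq C(1+t)N^{-c},\qquad t>0.
\]
Convolve both laws with the Cauchy kernel of width $\kappa\in(0,1)$. By Fourier inversion, the resulting densities differ by at most $C\kappa^{-2}N^{-c}$. By the local Lipschitz bounds, convolution changes each density at $-E$ by at most $C\kappa^{1/2}$. Taking $\kappa$ to be a small negative power of $N$, we get $|\varrho_x(-E)-\varrho(E)|\leq CN^{-c}$. Then \eqref{eq:b3} gives $b_3\leq CN^{-c}$.

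It remains to prove \eqref{eq:loc}, and we may assume $t\leq1/3$. Suppose that $x\in I$ is regular, that $\mathcal{B}$ occurs, and that $1+\|u(x)\|^2\geq t^{-2}$. Then $\|G'h\|\geq1/(2t)$ by \eqref{eq:close}. By \eqref{eq:bad}, \eqref{eq:average} and \eqref{eq:palm}, the left side of \eqref{eq:loc} is at most
\[
CN^{-c}+Ct^{\alpha/2}\,\E\left[\mathcal{X}(H')^{1/2};\mathcal{G}\right].
\]
The last expectation is bounded by Lemma~\ref{lem:resolvent}. \qed

\medskip

The exponent $c$ produced by this argument is small, and we do not expect it to be optimal. It deteriorates as $\Lambda(E)$ approaches $1$, because $\theta$ must then be small. The hypothesis $\Lambda(E)<1$ is used only to make the iteration in Step~4 contract. The argument says nothing about energies with $\Lambda(E)\geq1$.

\section{Appendix}

Here we prove the two facts used in Proposition~\ref{prop:form}. The second is a polynomial version of the classical principle that a heavy-tailed sum is comparable to its largest term \cite{Dar}.

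\begin{proposition}\label{prop:gauss}
Let $Q=\sum_k\mu_kg_k^2$ be a finite sum, where the $g_k$ are independent standard normal variables and $|\mu_1|\geq|\mu_2|\geq\dots>0$. Define $r$ by \eqref{eq:r}. On $\R\setminus\{0\}$ the density $f$ of $Q$ is locally Lipschitz and satisfies $f(x)\leq Cr/|x|$ and $|f'(x)|\leq Cr^2/x^2$, with an absolute constant $C$.
\end{proposition}

\begin{proof}
We may assume that there are at least five terms. Otherwise we append equal small coefficients, which multiplies $r$ by at most $5$, let them tend to zero, and use the Arzel\`a-Ascoli theorem. By symmetry we may take $x>0$.

The characteristic function $\chi(t)=\prod_k(1-2i\mu_kt)^{-1/2}$ is holomorphic for $\re t\neq0$. Put $T=1/|\mu_5|$ and $\kappa=1/(4r)$. Let $t=u-iv$ with $0\leq v\leq\kappa(|u|\wedge T)$. Then
\[
|1-2i\mu_kt|\geq\max\{2|\mu_ku|,\ 1-2|\mu_k|v\}.
\]
Let $l\leq5$ be the first index with $|\mu_l|(|u|\wedge T)\leq1$. For $k<l$ the right side is at least $1$. Moreover $\sum_{k\geq l}2|\mu_k|v\leq2r\kappa=1/2$, so $\prod_{k\geq l}(1-2|\mu_k|v)\geq1/2$. When $|u|\geq T$, we use $2|\mu_ku|\geq|u|/T$ for $k\leq5$. Altogether,
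\[
|\chi(t)|\leq2\left(1\wedge(T/|u|)^{5/2}\right).
\]
We can therefore move the contour in the Fourier inversion formula to $v=\kappa(|u|\wedge T)$. For $j=0,1$ this gives
\begin{align*}
|f^{(j)}(x)|&\leq C\int_0^\infty u^je^{-\kappa x(u\wedge T)}\left(1\wedge(T/u)^{5/2}\right)du\\
&\leq C(\kappa x)^{-j-1}+CT^{j+1}e^{-\kappa xT}\leq C(\kappa x)^{-j-1}.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop:summax}
Let $d_1,\dots,d_n$ be independent copies of a positive multiple of $d$, except that one of them may be a positive constant. Let $S$ be the sum, and $T$ the maximum, of the terms
\[
a_{j_1\dots j_k}d_{j_1}\cdots d_{j_k},\qquad1\leq j_1,\dots,j_k\leq n,
\]
whose coefficients are nonnegative and not all zero. Then $\E(S/T)^p\leq C$ for every $p\geq1$, with $C$ depending only on $\alpha$, $k$ and $p$.
\end{proposition}

\begin{proof}
First consider independent terms $Y_j=a_jd_j^{\,l}$, where $a_j>0$, $1\leq l\leq k$, and all $d_j$ are random. Their tail index $\alpha/l$ is less than $1$, so $\E[Y_j;Y_j\leq t]\leq Ct\,\P\{Y_j>t\}$ for all $t>0$. With $F_j(t)=\P\{Y_j\leq t\}$, it follows that
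\[
\E[Y_j/t\mid Y_j\leq t]\leq1\wedge\frac{C(1-F_j(t))}{F_j(t)}\leq C_1\log\frac1{F_j(t)}
\]
for some $C_1\geq1$. Condition on the index and the value $T$ of the maximum. The other terms are then independent, each conditioned to be at most $T$. Let $\kappa=1/(4C_1)$. Since $e^{\kappa y}\leq1+2\kappa y$ on $[0,1]$, the conditional mean of $\exp(\kappa(S/T-1))$ is at most $\prod_jF_j(T)^{-1/2}$. The variable $\prod_jF_j(T)$ is uniform on $(0,1)$. Hence $\E\exp(\kappa(S/T-1))\leq2$, which settles this case.

In general, sort the tuples according to which of their entries coincide and which are equal to the index of the constant. The number of classes depends only on $k$, so it is enough to treat one class. Its terms have the form $a'_{i_1\dots i_m}d_{i_1}^{\,l_1}\cdots d_{i_m}^{\,l_m}$, with distinct indices of random variables. If $m=0$ there is only one term.

If $m\geq1$, color the indices independently and uniformly with $m$ colors, and keep the terms in which $i_b$ has color $b$ for every $b$. The sum over the class is $m^m$ times the average, over colorings, of the retained sum. By Jensen's inequality it suffices to treat one coloring whose retained sum is not zero. For the retained terms put
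\[
S_b=\sum_{i_{b+1},\dots,i_m}\ \max_{i_1,\dots,i_b}\ a'_{i_1\dots i_m}d_{i_1}^{\,l_1}\cdots d_{i_m}^{\,l_m},\qquad0\leq b\leq m.
\]
Then $S_0$ is their sum and $S_m$ is their maximum. Given the variables of colors other than $b$, the quantity $S_{b-1}$ is a sum over $i_b$ of the type considered first, and its largest summand is at most $S_b$. So each ratio $S_{b-1}/S_b$ has bounded moments of all orders. By H\"older's inequality, so does $S_0/S_m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABL} A.~Aggarwal, C.~Bordenave, and P.~Lopatto. Mobility edge for L\'evy matrices. arXiv:2210.09458, 2022.

\bibitem{ALY} A.~Aggarwal, P.~Lopatto, and H.-T. Yau. GOE statistics for L\'evy matrices. {\em J. Eur. Math. Soc.}, 23:3707--3800, 2021.

\bibitem{AM} M.~Aizenman and S.~Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. {\em Comm. Math. Phys.}, 157:245--278, 1993.

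\bibitem{AGG} R.~Arratia, L.~Goldstein, and L.~Gordon. Two moments suffice for Poisson approximations: the Chen-Stein method. {\em Ann. Probab.}, 17:9--25, 1989.

\bibitem{ABP} A.~Auffinger, G.~Ben~Arous, and S.~P\'ech\'e. Poisson convergence for the largest eigenvalues of heavy tailed random matrices. {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 45:589--610, 2009.

\bibitem{Bap} V.~Bapst. The large connectivity limit of the Anderson model on tree graphs. {\em J. Math. Phys.}, 55:092101, 2014.

\bibitem{BHJ} A.~D. Barbour, L.~Holst, and S.~Janson. {\em Poisson approximation}. Oxford University Press, 1992.

\bibitem{BAG} G.~Ben~Arous and A.~Guionnet. The spectrum of heavy tailed random matrices. {\em Comm. Math. Phys.}, 278:715--751, 2008.

\bibitem{BBP} A.~Bendikov, A.~Braverman, and J.~Pike. Poisson statistics of eigenvalues in the hierarchical Dyson model. arXiv preprint, October 2015.

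\bibitem{BG} C.~Bordenave and A.~Guionnet. Localization and delocalization of eigenvectors for heavy-tailed random matrices. {\em Probab. Theory Related Fields}, 157:885--953, 2013.

\bibitem{CB} P.~Cizeau and J.-P. Bouchaud. Theory of L\'evy matrices. {\em Phys. Rev. E}, 50:1810--1822, 1994.

\bibitem{Dar} D.~A. Darling. The influence of the maximum term in the addition of independent random variables. {\em Trans. Amer. Math. Soc.}, 73:95--107, 1952.

\bibitem{FZ} J.~Fan and G.~Zou. Poisson statistics of one-dimensional random band matrices. arXiv:2609.23389, 2026.

\bibitem{LLR} M.~R. Leadbetter, G.~Lindgren, and H.~Rootz\'en. {\em Extremes and related properties of random sequences and processes}. Springer, 1983.

\bibitem{MD} J.~D. Miller and B.~Derrida. Weak-disorder expansion for the Anderson model on a tree. {\em J. Statist. Phys.}, 75:357--388, 1994.

\bibitem{Min} N.~Minami. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. {\em Comm. Math. Phys.}, 177:709--725, 1996.

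\bibitem{ST} G.~Samorodnitsky and M.~S. Taqqu. {\em Stable non-Gaussian random processes}. Chapman \& Hall, 1994.

\bibitem{SW} B.~Simon and T.~Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. {\em Comm. Pure Appl. Math.}, 39:75--90, 1986.

\bibitem{vSW} P.~von Soosten and S.~Warzel. The phase transition in the ultrametric ensemble and local stability of Dyson Brownian motion. arXiv:1705.00923, 2017.

\bibitem{Sos} A.~Soshnikov. Poisson statistics for the largest eigenvalues of Wigner random matrices with heavy tails. {\em Electron. Comm. Probab.}, 9:82--91, 2004.

\bibitem{Zol} V.~M. Zolotarev. {\em One-dimensional stable distributions}. American Mathematical Society, 1986.

\end{thebibliography}

\end{document}
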